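# Local universality for elliptic random matrices at every degree of non-Hermiticity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the local eigenvalue statistics of real, complex and quaternion elliptic random matrices are those of the elliptic Ginibre ensemble with the same covariance. The correlation parameter $\tau\in[0,1]$ may depend arbitrarily on the dimension, and the spectral point may lie in the bulk or at the edge. Only two moments are matched, and the entries may be discrete. In particular, the interpolating Airy and sine processes of weak non-Hermiticity are universal for $\beta=1,2,4$.

## 1. Introduction

Let $\mathbb F$ be $\mathbb R$, $\mathbb C$ or $\mathbb H$, and let $\beta=\dim_{\mathbb R}\mathbb F$. Put $d=1$ for $\mathbb R,\mathbb C$ and $d=2$ for $\mathbb H$, and embed $\mathbb F$ in $\mathcal A=M_d(\mathbb C)$ in the usual way. A matrix in $M_N(\mathbb F)$ then has $dN$ complex eigenvalues $\lambda_k$.

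Let $W_1,W_2$ be independent $N\times N$ matrices with independent standard $\mathbb F$-Gaussian entries, $\mathbb E|w|^2=1$. The elliptic Ginibre ensemble is
$$X^G=\sqrt{\frac{\tau}{2N}}\,(W_1+W_1^*)+\sqrt{\frac{1-\tau}{N}}\,W_2 .$$
Call $X=(x_{ij})\in M_N(\mathbb F)$ **$\tau$-elliptic** if the following hold, with constants independent of $N$ and $\tau$.

1. The pairs $(x_{ij},x_{ji})$, $i<j$, and the diagonal entries are independent and centred, and $\mathbb E|x_{ij}|^p\le C_pN^{-p/2}$ for all $p\ge1$.
2. For $i<j$, the vector $(x_{ij},x_{ji})\in\mathbb R^{2\beta}$ has the same covariance as in $X^G$.
3. $\mathbb E|x_{ii}-x_{ii}^*|^2\le C_0(1-\tau)/N$.

The entries need not be identically distributed, and the Hermitian and anti-Hermitian parts need not be independent. An example is a matrix of fair signs $\pm N^{-1/2}$ in which each $x_{ji}$ equals $x_{ij}$ with probability $(1+\tau)/2$.

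For a centre $z_N$ and a scale $\ell_N$, let
$$\Xi_N=\sum_k\delta_{(\lambda_k(X)-z_N)/\ell_N},$$
and define $\Xi_N^G$ likewise from $X^G$. The symbol $\Rightarrow$ denotes convergence in distribution, in the vague topology for measures.

**Theorem 1.** *Let $\tau_N\in[0,1]$ be any sequence and let $X$ be $\tau_N$-elliptic. Let $z_N\in\mathbb C$ be bounded, and suppose that for some $c>0$*
$$c\max\Big(\frac1N,\sqrt{\frac{1-\tau_N}{N}}\Big)\le \ell_N\le \frac1{c\sqrt N}. \tag{1}$$
*Suppose $\Xi_N^G\Rightarrow\Xi$, and that either $N\ell_N\to\infty$ or the law of $\Xi$ is invariant under real translations. Then $\Xi_N\Rightarrow\Xi$. The same holds along subsequences.*

The range (1) contains the eigenvalue spacing at every point of the spectrum, for every $\tau_N$. Combining the theorem with known Gaussian limits gives the following.

**Corollary 2.** *The following limits hold for all $\tau_N$-elliptic matrices. Here $0<\alpha<\infty$, and $N$ is even when $\beta=1$, as in the cited computations.*

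* ***Weakly non-Hermitian edge.*** *If $(dN)^{1/3}(1-\tau_N)\to\alpha$, $z_N=1+\tau_N$ and $\ell_N=(dN)^{-2/3}$, the limit is the interpolating Airy process of Bender [Be] for $\beta=2$ and of Akemann–Phillips [AP1] for $\beta=1,4$.*
* ***Weakly non-Hermitian bulk.*** *If $N(1-\tau_N)\to\alpha$, $z_N=E\in(-2,2)$ and $\ell_N=1/N$, the limit is the interpolating sine process of [FKS1, ACV] for $\beta=2$, of [BES] for $\beta=4$, and (at $E=0$) of [FN] for $\beta=1$.*
* ***Strong non-Hermiticity.*** *If $\tau<1$ is fixed and $\ell_N=N^{-1/2}$, the limits are the Ginibre bulk and edge processes. See [ACV, HW] for $\beta=2$, and [FN, BE] for $\beta=1,4$ on the real axis.*

### Previous results

Universality in the weakly non-Hermitian bulk was predicted by Fyodorov, Khoruzhenko and Sommers [FKS2]. Akemann and Phillips conjectured it for all the interpolating kernels [AP2], and it is the first open problem of [AP1]. The best results I know are these.

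* For $\tau=1$, bulk and edge universality are classical; see [EY], and [BEYY] for fixed energy. Bourgade and Huang [BH] recently gave a proof by loop equations.
* For $\tau=0$ and $\beta=1,2$, Tao and Vu [TV] proved a four moment theorem. With two moments, the edge is due to Cipolloni, Erdős and Schröder [CES]. The bulk is due to Maltsev and Osman [MO], Osman [O2], and Dubova and Yang [DY].
* For fixed $0<\tau<1$, the elliptic law [NO] and a local elliptic law [AK] are known. They do not determine microscopic statistics.
* In the weakly non-Hermitian bulk with $\beta=2$, Akemann, Cikovic and Venker [ACV] treated trace-constrained Gaussian ensembles. Osman [O1] treated matrices whose Hermitian and anti-Hermitian parts are independent Wigner matrices with smooth densities.

To my knowledge, Theorem 1 is new:

* at the weakly non-Hermitian edge, for every $\beta$;
* for every fixed $\tau\in(0,1)$, and in the intermediate regimes;
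* in the weakly non-Hermitian bulk, outside the class of [O1];
* for non-Hermitian quaternion matrices, even at $\tau=0$.

The theorem concerns convergence in distribution of local processes. It makes no claim about convergence of correlation functions, about the rightmost eigenvalue, or about the chiral (Bessel) part of the conjecture in [AP2].

### Method

We use Girko's Hermitization and Lindeberg replacement, as in [TV, CES]. With only two matching moments, the fourth-order terms have total size of order one. The new step is to compute them.

Making a few rows Gaussian costs little, so expected derivatives of a local observable are approximately rotation invariant. This expresses a fourth derivative in one entry through derivatives along short cycles of distinct indices. Finite-rank loop equations then contract each cycle to a point. What remains is an infinitesimal translation of the spectrum on the scale $1/N$, which a band-limited average absorbs.

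The proof uses no Dyson Brownian motion, no formula for Gaussian-divisible matrices, and no previously known local law.

## 2. A priori bounds

We write $\tau,\ell$ for $\tau_N,\ell_N$, and take the constants $C_p$ large enough that $X^G$ is $\tau$-elliptic. All estimates are uniform over $\tau$ and over the class of $\tau$-elliptic matrices.

An event holds with overwhelming probability (w.o.p.) if it fails with probability $O(N^{-K})$ for every $K$. We write $\xi\prec a$ if $|\xi|\le N^\gamma a$ w.o.p. for every $\gamma>0$.

Let $\mathcal E$ be the standard real basis of $\mathbb F$, and let $\operatorname{tr}$ be the complex trace. Then
$$\frac1\beta\sum_{e\in\mathcal E}ebe^*=\frac1d\operatorname{tr}b\qquad(b\in\mathcal A). \tag{2}$$
For $i\neq j$, the coordinates of $x_{ij}$ are uncorrelated with variance $1/(\beta N)$, and $x_{ji}-\tau x_{ij}^*$ is uncorrelated with $x_{ij}$.

For $Y=X-z$ and $\eta>0$ define
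$$R=(Y^*Y+\eta^2)^{-1},\quad \tilde R=(YY^*+\eta^2)^{-1},\quad G=RY^*=Y^*\tilde R,$$
$$L=\log\det(Y^*Y+\eta^2),\qquad m=\frac{\operatorname{tr}G}{dN},\qquad v=\frac{\eta\operatorname{tr}R}{dN},$$
$$\mathcal G=\begin{pmatrix}-i\eta&Y\\Y^*&-i\eta\end{pmatrix}^{-1}=\begin{pmatrix}i\eta\tilde R&G^*\\G&i\eta R\end{pmatrix},\qquad |\mathcal G|=(\mathcal G^*\mathcal G)^{1/2}.$$
Since $\mathcal G$ is normal, its scalar entries satisfy $|\mathcal G_{xy}|^2\le|\mathcal G|_{xx}|\mathcal G|_{yy}$.

**Lemma 3.** *Simultaneously for bounded $z$ and $N^{-2}\le\eta\le1$,*
$$\max_x|\mathcal G|_{xx}\prec1+(N\eta)^{-1}. \tag{3}$$
*If $N^{-3/4}\le\eta\le N^{-1/4}$, then also*
$$v(m+\tau\bar m+\bar z)\prec N^{-1/8},\qquad 1+zm+\tau m^2-v^2\prec N^{-1/8}. \tag{4}$$

*Proof.* Regard $\mathcal G$ as an $N\times N$ array of $2d\times2d$ blocks $\mathcal G_{ij}$, and put
$$\mathsf h_{ij}=\begin{pmatrix}0&x_{ij}\\x_{ji}^*&0\end{pmatrix}.$$
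Fix $\gamma>0$ and first let $\eta\ge N^{-1+\gamma}$. If $\mathcal G^{(i)}$ is the resolvent with index $i$ removed, Schur's formula reads
$$-\mathcal G_{ii}^{-1}=\begin{pmatrix}i\eta&z\\\bar z&i\eta\end{pmatrix}-\mathsf h_{ii}+\sum_{k,l\ne i}\mathsf h_{ik}\mathcal G^{(i)}_{kl}\mathsf h_{il}^* .$$
The $\mathsf h_{ik}$ are independent of one another and of $\mathcal G^{(i)}$. By the standard large deviation bounds for quadratic forms [BK], the sum equals its conditional mean up to $O_\prec(N^{-1}\|\mathcal G^{(i)}\|_{HS})$.

Removing an index changes $N^{-1}\sum_k\mathcal G_{kk}$ by $O(1/(N\eta))$, by the rank inequality. Using this, (2), and $\mathcal G^*\mathcal G=\operatorname{Im}\mathcal G/\eta$, we get
$$-\mathcal G_{ii}^{-1}=\begin{pmatrix}i(\eta+v)&z+\tau m\\\bar z+\tau\bar m&i(\eta+v)\end{pmatrix}+O_\prec\Big(\sqrt{\frac{1+v}{N\eta}}\Big). \tag{5}$$
A net argument makes this simultaneous in $i,z,\eta$.

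If $v\ge2$, the imaginary part of (5) gives $\|\mathcal G_{ii}\|\le2/v\le1$ for all $i$, and hence $v\le1$. So $v\le2$ w.o.p. (This is the density bound of Erdős, Schlein and Yau; see [EY].) By the spectral theorem,
$$|\mathcal G(\eta)|\le C\sum_{k\ge0}\operatorname{Im}\mathcal G(2^k\eta). \tag{6}$$
Therefore $\operatorname{tr}|\mathcal G|\le CN\log N$, and $\|\mathcal G_{ii}\|\le C\log N$ for at least one $i$. The main term of (5) does not depend on $i$, so this bound holds for all $i$, with a larger $C$.

As $\eta\operatorname{Im}\mathcal G_{xx}$ increases with $\eta$, it follows that $\operatorname{Im}\mathcal G_{xx}\le C\log N\,(1+N^\gamma/(N\eta))$ for all $\eta>0$. Now (6) gives (3). To obtain (4), multiply (5) by $\mathcal G_{ii}$, average over $i$, and take traces of the $d\times d$ blocks. ∎

Taking $\eta=1/N$ in (3), the singular values $\sigma_k$ of $X-z$ satisfy
$$\sum_k(\sigma_k+N^{-1})^{-1}\prec N. \tag{7}$$

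### Two cases

If $1-\tau\le N^{-1/24}$, truncation and the matrix Bernstein inequality give $\|X-X^*\|\prec N^{-1/48}$. This norm bounds all $|\operatorname{Im}\lambda_k|$. If moreover $|\operatorname{Im}z_N|>N^{-1/100}$, both $\Xi_N$ and $\Xi_N^G$ tend to the empty process, and Theorem 1 is trivial. Passing to subsequences, we may therefore assume one of the following.

* **Case A:** $1-\tau\le N^{-1/24}$ and $|\operatorname{Im}z_N|\le N^{-1/100}$. We put $\omega=\operatorname{Re}z_N$.
* **Case B:** $1-\tau> N^{-1/24}$. By (1), $N\ell\ge N^{1/3}$ for large $N$.

## 3. Observables and approximate invariance

Fix a sufficiently small absolute constant $\varepsilon>0$. We write $a\lesssim b$ if $|a|\le N^{C\varepsilon}b$ for large $N$, where $C$ is absolute. We write $a\approx b$ if $a-b\lesssim N^{-1/100}$.

An **observable** is a function on $M_N(\mathcal A)$ of the form
$$\Phi=g(\Lambda),\qquad \Lambda=\int L\,d\nu:=\sum_{j=1}^2\int\phi_j(\zeta)\,L(z_N+\ell\zeta,\eta_j)\,d^2\zeta .$$
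Here $\eta_j\in[N^{-1-\varepsilon},N^{-1}]$, and $g$ is a fixed smooth function, bounded together with each derivative. The $\phi_j$ are fixed, real, bounded and compactly supported, and $\int(\phi_1+\phi_2)=0$. Thus **$\nu$ has total mass zero**.

For real $s$ put $\Phi_s(X)=\Phi(X+s/N)$. In Sections 3 and 4 we take $|s|\le N^\varepsilon$ and absorb the shift into $\nu$. Then $z-z_N\lesssim\ell$ on the support of $\nu$.

Let $\partial_V$ be the real directional derivative in the direction $V\in M_N(\mathcal A)$. For $a\in\mathcal A$, let $\partial_{ij}^a=\partial_{aE_{ij}}$, where $E_{ij}$ is a matrix unit. This is real-linear in $a$. Direct differentiation gives
$$\partial_VL=2\operatorname{Re}\operatorname{tr}GV,\qquad 
\partial_V\partial_WL=2\operatorname{Re}\operatorname{tr}\big(-GVGW+\eta^2RV^*\tilde RW\big). \tag{8}$$

A matrix is *local* if it has a bounded number of nonzero entries. A *monomial* is a product $D=\partial_{V_1}\cdots\partial_{V_n}$ with $n\le10$, each $V_r$ local, and $\|V_r\|\lesssim1$. It is an *$\mathbb F$-monomial* if all $V_r\in M_N(\mathbb F)$.

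By (3) and the resolvent expansion, w.o.p. all entries of $\mathcal G$ at $X+B$ are $\lesssim1$. This holds simultaneously for $\eta\ge N^{-1-\varepsilon}$ and all local $B$ with $\|B\|\le N^{-3\varepsilon}$. Derivatives of $L$ are polynomials in these entries, so for such $B$
$$D\Phi_s(X+B)\lesssim1\quad\text{w.o.p.},\qquad\text{while}\quad|D\Phi_s|\le N^C\ \text{ everywhere}. \tag{9}$$
We may thus Taylor expand around zero in one pair $(x_{ij},x_{ji})$ or in one diagonal entry. A remainder of order $k$ has expectation $\lesssim N^{-k/2}$. Write
$$[D]=\mathbb E\,D\Phi_s(X),\qquad u(s)=\mathbb E\,\Phi_s(X).$$

**Lemma 4.**

*(a) Let $U\in M_N(\mathbb F)$ be unitary with $U-1$ local, and let $n\le6$. Then*
$$[\partial_{UV_1U^*}\cdots\partial_{UV_nU^*}]-[\partial_{V_1}\cdots\partial_{V_n}]\lesssim N^{-1/2}.$$

*(b) If $i\ne j$ and $D$ has degree three, with all directions supported on the entries $(i,j),(j,i)$, then $[D]\lesssim N^{-1}$.*

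*Proof.* (a) Replace the rows and columns on which $U$ acts by those of an independent $X^G$, one pair at a time. Each of the $O(N)$ pairs costs $\lesssim N^{-3/2}$, because two moments match. Each of the $O(1)$ diagonal entries costs $\lesssim N^{-1}$. Both the law of the resulting matrix and the function $\Phi_s$ are invariant under conjugation by $U$.

(b) Changing the sign of all pairs $(x_{ik},x_{ki})$, $k\ne i$, is a unitary conjugation, and it turns $[D]$ into $-[D]$. Make these changes one at a time. All intermediate matrices are $\tau$-elliptic.

The step $k=j$ costs $\lesssim N^{-3/2}$. For $k\neq j$, up to an error $\lesssim N^{-2}$, the cost is a bounded combination of terms $N^{-3/2}[D'D]$, where $D'$ has degree three in the entries $(i,k),(k,i)$. The monomial $D'D$ is odd under the sign change at $j$. So $[D'D]\lesssim N^{-1/2}$ by (a). Summing over $k$ gives $2[D]\lesssim N^{-1}$. ∎

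Gains from an index occurring an odd number of times, as in (b), are familiar from Green function comparison arguments.

## 4. The fourth derivatives

**Proposition 5.** *Let $i\ne j$ and $x,y\in\mathbb F$ with $|x|,|y|\le1$. In Case A,*
$$[(\partial_{ij}^x+\partial_{ji}^{x^*})^4]\approx12|x|^4\big((\omega^3-2\omega)u'+\omega^2u''\big),\qquad[(\partial_{ii}^1)^2]\approx\omega u'+u''.$$
*In Case B,*
$$[(\partial_{ij}^x+\partial_{ji}^y)^4]\approx0,\qquad[(\partial_{ii}^x)^2]\approx0 .$$

The proof occupies this section.

### 4.1 Splitting an index

Let $T$ be a 4-linear form on $\mathbb R^2$ that is $O(2)$-invariant up to $\approx$. Reflections show that components with an odd number of indices equal to 1 are $\approx0$. Evaluating $T$ on four copies of $(1,1)/\sqrt2$, and using the swap of coordinates, gives
$$T_{1111}\approx T_{1122}+T_{1212}+T_{1221}.$$

Put $\delta_{pq}=\partial_{pq}^x+\partial_{qp}^y$ and let $i,j,k,l$ be distinct. By Lemma 4(a), we may apply this identity in the coordinate plane $\{i,k\}$, obtaining $[\delta_{ij}^4]\approx3[\delta_{ij}^2\delta_{kj}^2]$. Applying it again in the plane $\{j,l\}$ gives
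$$[\delta_{ij}^4]\approx3[\delta_{ij}^2\delta_{kl}^2]+6[\delta_{ij}\delta_{kj}\delta_{kl}\delta_{il}]. \tag{10}$$
The same identity, applied to $T_{pqrt}=[\partial_{pq}^x\partial_{rt}^x]$, gives
$$[(\partial_{ii}^x)^2]\approx[\partial_{ii}^x\partial_{jj}^x]+[\partial_{ij}^x\partial_{ij}^x]+[\partial_{ij}^x\partial_{ji}^x]. \tag{11}$$
If a derivative in the entry $(p,q)$ is drawn as an edge from $p$ to $q$, every term on the right of (10) and (11) is a disjoint union of cycles.

### 4.2 A loop equation

We shall differentiate approximate identities by the following principle.

**(FD)** *Suppose that $\mathcal R$ satisfies the derivative bounds (9). Suppose that w.o.p. $\mathcal R(X+B)\lesssim N^{-1/24}$ for all local $B\in M_N(\mathbb F)$ with $\|B\|\le N^{-3\varepsilon}$. Then $\mathbb E\,D\mathcal R(X)\approx0$ for every $\mathbb F$-monomial $D$ of degree at most 3.*

Indeed, approximating $D$ by finite differences of step $t=N^{-1/96}$ gives $D\mathcal R\lesssim t^{-3}N^{-1/24}+t$ w.o.p.

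For $D=\partial_{V_1}\cdots\partial_{V_n}$ and a matrix $Q$, define
$$D\triangleleft Q=\sum_r\partial_{V_1}\cdots\partial_{V_rQ}\cdots\partial_{V_n},$$
and define $Q\triangleright D$ in the same way with $QV_r$. Given $D$ and indices $p,q$, possibly equal, call $k$ *fresh* if it differs from $p,q$ and does not occur in $D$.

**Lemma 6.** *Let $D$ be an $\mathbb F$-monomial of degree at most 2, let $k$ be fresh, and let $a\in\mathcal A$ with $\|a\|\lesssim1$. Then*
$$[(\partial_{kp}^1+\tau\partial_{pk}^1)\partial_{kq}^aD]\approx[\partial_{pq}^{z_Na}D]-[D\triangleleft aE_{pq}], \tag{12}$$
$$[(\partial_{pk}^1+\tau\partial_{kp}^1)\partial_{qk}^aD]\approx[\partial_{qp}^{z_Na}D]-[aE_{qp}\triangleright D]. \tag{13}$$

*Proof.* Let $Q=aE_{pq}$, and let $\mathcal R(X)$ be the derivative of $\Phi_s$ at $X$ in the direction $(X-z_N)Q$. We have $GY=1-\eta^2R$, and $\nu$ has mass zero. Hence
$$\mathcal R=g'(\Lambda)\int2\operatorname{Re}\operatorname{tr}\big(((z-z_N)G-\eta^2R)Q\big)\,d\nu\lesssim N^{-1/2}.$$
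By (FD), $\mathbb E D\mathcal R\approx0$. On the other hand, the product rule gives
$$D\mathcal R=\sum_l\partial_{lq}^{\,x_{lp}a}D\Phi_s-\partial_{pq}^{z_Na}D\Phi_s+(D\triangleleft Q)\Phi_s,$$
where the coefficient $x_{lp}a$ is not differentiated.

The $O(1)$ indices $l$ that are not fresh contribute $\lesssim N^{-1/2}$ to the expectation. For fresh $l$, Taylor expansion in $(x_{lp},x_{pl})$ gives
$$\mathbb E\,\partial_{lq}^{\,x_{lp}a}D\Phi_s-\frac1{\beta N}\sum_{e\in\mathcal E}[(\partial_{lp}^e+\tau\partial_{pl}^{e^*})\partial_{lq}^{ea}D]\lesssim N^{-3/2}.$$
By Lemma 4(a), applied with a diagonal unitary at $l$ and a transposition, each bracket is $\approx$ the left side of (12). This proves (12).

For (13), argue in the same way with the direction $aE_{qp}(X-z_N)$ and the identity $YG=1-\eta^2\tilde R$. ∎

### 4.3 Proof of Proposition 5 in Case A

Let $h_{pq}=\partial_{pq}^1+\partial_{qp}^1$, so that $h_{pp}=2\partial_{pp}^1$. Add (12) and (13) with $a=1$, and use $\tau\approx1$ and $z_N\approx\omega$:
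$$[h_{pk}h_{kq}D]\approx\omega[h_{pq}D]-[D\triangleleft E_{pq}+E_{qp}\triangleright D]. \tag{14}$$
Let $p,q,r,k$ be distinct. Since $u'=N^{-1}\sum_l[\partial_{ll}^1]$, Lemma 4(a) gives $[\partial_{pp}^1]\approx u'$. Similarly $[\partial_{pp}^1\partial_{qq}^1]\approx u''$. Repeated use of (14), including its case of equal endpoints, yields
$$\begin{aligned}
[h_{pk}^2]&\approx2\omega u',\qquad\qquad [h_{pk}^2h_{qr}^2]\approx4\omega^2u'',\\
[h_{pk}h_{kq}h_{qp}]&\approx\omega[h_{pq}^2]-2[\partial_{qq}^1]\approx2(\omega^2-1)u',\\
[h_{pk}h_{kq}h_{qr}h_{rp}]&\approx\omega[h_{pq}h_{qr}h_{rp}]-[h_{qr}^2]\approx2(\omega^3-2\omega)u'.
\end{aligned}$$
A diagonal unitary conjugation turns $\partial_{ij}^x+\partial_{ji}^{x^*}$ into $|x|h_{ij}$, so (10) gives the first formula. By (11) and Lemma 4(a), $[(\partial_{ii}^1)^2]\approx u''+\frac12[h_{ij}^2]$, which gives the second. ∎

### 4.4 Proof of Proposition 5 in Case B

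We first show that $m$ is nearly constant on the support of $\nu$.

**Lemma 7.** *In Case B there is a deterministic $m_0\lesssim1$ such that, w.o.p.,*
$$\int|m-m_0|\,d|\nu|\lesssim N^{-1/24}$$
*at every matrix $X+B$ with $B$ as in (FD).*

*Proof.* First take $B=0$, $|z-z_N|\le N^{-1/3}$ and $N^{-3/4}\le\eta\le N^{-1/4}$. Since $m,v\prec1$, we may replace $z$ by $z_N$ in (4).

* If $v\ge N^{-1/24}$, then $m+\tau\bar m+\bar z_N\prec N^{-1/12}$. Since $1-\tau>N^{-1/24}$, $m$ is within $O_\prec(N^{-1/24})$ of the unique zero of this expression.
* Otherwise $1+z_Nm+\tau m^2\prec N^{-1/12}$. Factor this polynomial as $(1+b_1m)(1+b_2m)$. One factor is $\prec N^{-1/24}$. Since $m\prec1$, $m$ is within $O_\prec(N^{-1/24})$ of the root $-1/b_j$ of that factor.

So $m$ stays near a set of at most three points. It is continuous on a connected parameter set, so its range has diameter $\prec N^{-1/24}$.

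Put $m_0=\mathbb E\,m(z_N,N^{-1/4})$. Group the entries of $X$ by $\min(i,j)$. Changing one group changes $m$ by $O(1/(N\eta))$, by the rank inequality. McDiarmid's inequality then gives $m(z_N,N^{-1/4})-m_0\prec N^{-1/4}$. Consequently, with $\eta_*=N^{-3/4}$,
$$m(z,\eta_*)-m_0\prec N^{-1/24}.$$
By the rank inequality this also holds at $X+B$.

Now work at $X+B$, in the variable $\zeta$. We have
$$\partial_\eta L=2dNv,\qquad\partial_\zeta L=-dN\ell\,m,\qquad\partial_z\partial_{\bar z}L=\eta^2\operatorname{tr}R\tilde R\ge0.$$
Thus $F=L(\cdot,\eta_*)-L(\cdot,\eta_j)\lesssim N^{1/4}$, and both terms of $F$ have gradient $\lesssim N\ell$. For a fixed smooth cutoff $\chi\ge0$, both terms satisfy $\int\chi|\Delta L|=-\int\nabla\chi\cdot\nabla L\lesssim N\ell$. Therefore
$$\int\chi|\nabla F|^2=-\int F\,\nabla\chi\cdot\nabla F-\int F\chi\,\Delta F\lesssim N^{1/4}N\ell .$$
This says that $\int\chi\,|m(\cdot,\eta_*)-m(\cdot,\eta_j)|^2\lesssim N^{1/4}/(N\ell)\le N^{-1/12}$, which completes the proof. ∎

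**Lemma 8.** *In Case B, let $D$ be an $\mathbb F$-monomial of degree at most 3, let $k$ be fresh, and let $\|a\|\lesssim1$. Then*
$$[\partial_{kk}^aD]\approx0,\qquad[\partial_{pk}^1\partial_{kq}^aD]\approx-[\partial_{pq}^{m_0a}D]. \tag{15}$$

*Proof.* By Lemma 4(a) and (FD), it suffices to bound the functions
$$\mathcal R_1=\frac1{\beta N}\sum_{l,e}\partial_{ll}^{eae^*}\Phi_s,\qquad
\mathcal R_2=\frac1{\beta N}\sum_{l,e}\partial_{pl}^{e^*}\partial_{lq}^{ea}\Phi_s+\partial_{pq}^{m_0a}\Phi_s$$
by $\lesssim N^{-1/24}$ at the matrices $X+B$. By (2) and (8),
$$\mathcal R_1=g'(\Lambda)\int2\operatorname{Re}(m\operatorname{tr}a)\,d\nu.$$
The bound on $\mathcal R_1$ follows from Lemma 7, because $\nu$ has mass zero.

For $\mathcal R_2$ we need a bound on products of resolvents. Let primes denote evaluation at a second point $(z',\eta')$. Rows and columns of $\mathcal G$ have squared norm $\operatorname{Im}\mathcal G_{xx}/\eta\lesssim N$. So the entries of a product of two matrices of the types $G,\eta R,\eta\tilde R$ are $\lesssim N$. Since $Y'-Y=z-z'$,
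$$(z-z')GG'=G-G'-\eta'^2G\tilde R'+\eta^2RG',\qquad(\bar z-\bar z')R\tilde R'=RG'-G\tilde R'.$$
It follows that
$$\frac{\|(GG')_{qp}\|+\eta^2\|(R\tilde R')_{qp}\|}{N}\lesssim\min\Big(1,\frac1{N|z-z'|}\Big)\le(N|z-z'|)^{-1/2}. \tag{16}$$
The integral of the right side against $|\nu|\otimes|\nu|$ is $O((N\ell)^{-1/2})=O(N^{-1/6})$. The same is true with $z'$ replaced by $\bar z'$. It is also true for the integral against $|\nu|$ with $z'=\bar z$.

When $\mathbb F=\mathbb R$ or $\mathbb H$, we have $\mathcal A=\mathbb F\oplus i\mathbb F$. Let $(x+iy)^\sharp=x-iy$ for $x,y\in\mathbb F$. This antilinear automorphism, applied entrywise, fixes $X+B$. So $G(z)^\sharp=G(\bar z)$ and $\tilde R(z)^\sharp=\tilde R(\bar z)$. The orthogonal projection onto $\mathbb F$ is $\pi(b)=(b+b^\sharp)/2$, and
$$\frac1\beta\sum_eebe=c_\beta(b^\sharp)^*,\qquad c_1=1,\quad c_4=-\tfrac12.$$
Indeed, both sides are complex-linear and they agree on $\mathbb F$. When $\mathbb F=\mathbb C$, $\pi$ is the identity and this sum vanishes; we put $c_2=0$.

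Now (8) and (2) give
$$\frac1{\beta N}\sum_{l,e}\partial_{pl}^{e^*}L'\;\partial_{lq}^{ea}L=\frac{4d}{\beta N}\operatorname{Re}\operatorname{tr}\big((G\,\pi(G'))_{qp}\,a\big),$$
$$\frac1{\beta N}\sum_{l,e}\partial_{pl}^{e^*}\partial_{lq}^{ea}L=-2\operatorname{Re}\operatorname{tr}(mG_{qp}a)+\frac{2c_\beta\eta^2}N\operatorname{Re}\operatorname{tr}\big((R(z)\tilde R(\bar z))_{qp}\,a\big).$$
By the chain rule and (16),
$$\mathcal R_2-g'(\Lambda)\int2\operatorname{Re}\operatorname{tr}\big((m_0-m)G_{qp}a\big)\,d\nu\lesssim N^{-1/6}.$$
Lemma 7 finishes the proof. ∎

We can now prove Proposition 5 in Case B. Consider a cycle on $n\ge1$ distinct indices. Each edge carries a derivative $\partial^b_{pq}$, with either orientation. All coefficients lie in $\mathbb F$, except that one marked edge may have a coefficient in $\mathcal A$. Multiply the cycle by an $\mathbb F$-monomial on other indices, with total degree at most 4. We claim that the bracket of this product is $\approx0$.

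For $n=1$ this is the first relation in (15). For $n\ge2$, let the marked edge be $\partial_{kq}^a$. The other edge at $k$ is $\partial_{kp}^x$ or $\partial_{pk}^x$, with $x\in\mathbb F$. By scaling and a diagonal unitary at $k$, we may take $x=1$.

Let $D$ be the product of the remaining factors. By (12) and (15), the bracket is $\approx$ a combination of terms $[\partial_{pq}^{a'}D]$ and $[D\triangleleft aE_{pq}]$.

* The first kind contains a marked cycle of length $n-1$.
* The second vanishes unless $n\ge3$ and the remaining edge at $p$ has the form $\partial_{rp}^y$. That edge then becomes $\partial_{rq}^{ya}$, leaving a marked cycle of length $n-2$.

The claim follows by induction. It applies to every term obtained by expanding the right sides of (10) and (11). ∎

## 5. Comparison with the Gaussian ensemble

**Proposition 9.** *Let $\psi$ be a Schwartz function on $\mathbb R$ with compactly supported Fourier transform. There are functions $\tilde\psi_N$, bounded in Schwartz space, with $\int\tilde\psi_N=\int\psi$, such that for every observable*
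$$\int\psi(s)\,\mathbb E\Phi_s(X)\,ds=\int\tilde\psi_N(s)\,\mathbb E\Phi_s(X^G)\,ds+O(N^{-1/200}).$$

*Proof.* Replace the pairs and diagonal entries of $X$ by Gaussian ones, one at a time. Let $u_n(s)$ be the expectation of $\Phi_s$ after step $n$. Put $t_n=N^{-2}$ for a pair and $t_n=N^{-1}$ for a diagonal entry, so that $\sum t_n\le2$. We claim that, for $|s|\le N^\varepsilon$,
$$u_{n-1}-u_n-t_n(a_nu_n'+b_nu_n'')\lesssim t_nN^{-1/100}, \tag{17}$$
where $a_n,b_n$ are bounded real numbers independent of $s$ and $\Phi$.

For a pair, expand to fourth order around the matrix in which this pair is zero. The remainder is $\lesssim N^{-5/2}$, and the terms of order at most two cancel. Because the pair is centred, the expected derivatives at that matrix differ by $\lesssim N^{-1}$ from the brackets of the ensemble after step $n$. The third-order terms are therefore $\lesssim N^{-5/2}$, by Lemma 4(b).

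The fourth-order terms are given by Proposition 5 and homogeneity. In Case A we first replace $x_{ji}$ by $x_{ij}^*$ in the direction of differentiation. Since $\mathbb E|x_{ji}-x_{ij}^*|^2=2(1-\tau)/N$, this costs $\lesssim N^{-2}\sqrt{1-\tau}\le N^{-2-1/48}$.

For a diagonal entry, expand to second order and use Proposition 5. In Case A we first replace $x_{ii}$ by its real part, using condition 3 of the definition. This proves (17), with $a_n=b_n=0$ in Case B.

Define $\psi_0=\psi$ and
$$\psi_n=\psi_{n-1}+t_n(-a_n\psi_{n-1}'+b_n\psi_{n-1}'').$$
Then
$$\hat\psi_n(\xi)=\hat\psi(\xi)\prod_{k\le n}\big(1-t_k(ia_k\xi+b_k\xi^2)\big).$$
The product is bounded by $\exp(C(1+|\xi|^2))$ on $\mathbb C$. By Cauchy's estimates, each of its derivatives is bounded on the support of $\hat\psi$, uniformly in $n$ and $N$. So the $\psi_n$ are bounded in Schwartz space, and they all have the same integral.

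Integrate (17) against $\psi_{n-1}$. The region $|s|>N^\varepsilon$ is negligible, since $u_n,u_n',u_n''$ are bounded by $N^C$. Integration by parts gives
$$\int\psi_{n-1}u_{n-1}-\int\psi_nu_n\lesssim t_nN^{-1/100}.$$
Sum over $n$, and let $\tilde\psi_N$ be the last $\psi_n$. ∎

From now on $\psi$ is a probability density of this kind. One may take the normalized squared modulus of the Fourier transform of a bump function.

## 6. Removing the regularization

Let $\mathbb D_r=\{|\zeta|<r\}$. We need a least singular value estimate only for the Gaussian ensemble, but it must be uniform in $\tau$.

**Lemma 10.** *Fix $0<\gamma<1$ and $r>0$. For large $N$, uniformly in bounded $z_*$,*
$$\int_{\mathbb D_r}\mathbb P\big(\sigma_{\min}(X^G-z_*-\ell\zeta)<N^{-1-\gamma}\big)\,d^2\zeta\le N^{-\gamma/5}.$$

*Proof.* Put
$$z=z_*+\ell\zeta,\qquad\rho=N^{-1-\gamma/4},\qquad\theta=\min\big(N^{-1-\gamma/2},\sqrt{(1-\tau)/N}\big).$$
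Write $X^G=X_0+\theta W$, where $W$ has standard $\mathbb F$-Gaussian entries and is independent of $X_0$. The matrix $X_0$ is $\sqrt{1-N\theta^2}$ times an elliptic Ginibre matrix, so (7) applies to it.

Condition on $X_0$ and take a singular value decomposition $X_0-z=\sum\sigma_ku_kv_k^*$. Define
$$\Pi=\sum_{\sigma_k<\rho}(\rho-\sigma_k)u_kv_k^*,\qquad K=\operatorname{rank}\Pi.$$
Then $X_0-z+\Pi=U\Sigma V^*$ with $\Sigma=\operatorname{diag}(\max(\sigma_k,\rho))$. By (7), $K\prec1$ and $\operatorname{tr}\Sigma^{-1}\prec1/\rho$. Hence
$$\mathbb E_W\|\theta\,\Sigma^{-1/2}U^*WV\Sigma^{-1/2}\|_{HS}^2\le C\theta^2(\operatorname{tr}\Sigma^{-1})^2\prec N^{-\gamma/2}.$$
Let $Y=X^G-z$ and $Z=Y+\Pi$. By Markov's inequality and a Neumann series, $\|Z^{-1}\|\le2/\rho$ outside an event of probability $N^{-\gamma/3}$.

*Suppose $\theta<N^{-1-\gamma/2}$.* Then $X_0$ is Hermitian. By (7), it has $\prec1$ eigenvalues in each interval of length $1/N$ in a bounded region. If $K>0$, then $\operatorname{Re}z$ is within $\rho$ of an eigenvalue. Since $\ell\ge c/N$, the set of such $\zeta\in\mathbb D_r$ has area $\prec N\rho=N^{-\gamma/4}$. For all other $\zeta$ we have $Y=Z$, and the lemma follows.

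*Suppose $\theta=N^{-1-\gamma/2}$.* For unit vectors $a,b\in\mathbb C^{dN}$ depending only on $X_0$, we claim that
$$\mathbb P_W(|b^*Y^{-1}a|>t/\theta)\le C/t. \tag{18}$$
Write $ab^*=V_1+iV_2$, where each $V_j\in M_N(\mathbb F)$ has complex rank at most 2 and Hilbert–Schmidt norm at most 1. If $V_j\neq0$, condition on all of $W$ except its real Gaussian coordinate $\xi$ along $V_j$. Then $P(\xi)=\det Y$ is almost surely a nonzero polynomial of degree at most 2, and
$$P'/P=\theta\operatorname{tr}(Y^{-1}V_j)/\|V_j\|_{HS}.$$
The event $|P'/P|>t/2$ forces $\xi$ to lie within $4/t$ of a root. This proves (18).

Apply (18) with $t=N^{\gamma/4}$ to the $K^2$ pairs $(u_l,v_k)$ occurring in $\Pi$. Outside an event of probability $N^{-\gamma/4+o(1)}$, we get $\|\Pi Y^{-1}\Pi\|\le\rho^2Kt/\theta$. The identity
$$Y^{-1}=Z^{-1}+Z^{-1}\Pi Z^{-1}+Z^{-1}\Pi Y^{-1}\Pi Z^{-1}$$
then gives $\|Y^{-1}\|\le6/\rho+4Kt/\theta<N^{1+\gamma}$. ∎

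Now fix $\eta=N^{-1-\varepsilon}$, regard $L$ as a function of $\zeta$ through $z=z_N+\ell\zeta$, and define
$$\mu_N=\frac1{4\pi}\Delta_\zeta L(\cdot,\eta)\ge0,\qquad w=L(\cdot,\eta)-L(\cdot,0)=\sum_k\log\Big(1+\frac{\eta^2}{\sigma_k^2}\Big)\ge0.$$
In the sense of distributions,
$$\Delta w=4\pi(\mu_N-\Xi_N). \tag{19}$$
Call a sequence of random measures *tight* if its mass on each fixed disc is tight.

**Lemma 11.** *Let $X$ be $\tau$-elliptic. If either $\Xi_N$ or $\mu_N$ is tight, then $\int_{\mathbb D_r}w\to0$ in probability for every $r$.*

*Proof. Step 1: $w$ is small outside a small set.* By (7),
$$\sum_k\sigma_k^{-2}\prec N^{2+2\gamma}\quad\text{when }\sigma_{\min}\ge N^{-1-\gamma}. \tag{20}$$
Let $\eta'=N^{-1-\varepsilon/2}$ and $T=L(\cdot,2\eta')-L(\cdot,\eta')$. Then
$$0\le T\le3\sum_k\frac{\eta'^2}{\sigma_k^2+\eta'^2}\prec1,$$
and $T\le3dN$ always. By (20), $T\prec N^{-\varepsilon/2}$ when $\sigma_{\min}\ge N^{-1-\varepsilon/4}$. Lemma 10 therefore gives $\mathbb E\int_{\mathbb D_{r'}}T\le N^{-\varepsilon/25}$ for the matrices $X^G+s/N$, for any fixed $r'$ and uniformly in $|s|\le N^\varepsilon$.

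Apply Proposition 9 to the nonnegative observable $\tanh\int_{\mathbb D_{r'}}T$. Choose $r'$ so that the shifted disc contains $\mathbb D_r$ whenever $|s|\le1$. We obtain, for $X$ itself,
$$\mathbb E\tanh\int_{\mathbb D_r}T\le CN^{-\varepsilon/25}.$$
If $\sigma_{\min}\le\eta'$, then $T\ge\log(5/2)$. Otherwise $w\prec N^{-\varepsilon}$ by (20). Put $\delta=N^{-\varepsilon/50}$. By Markov's inequality, for each fixed $r$, with probability tending to one,
$$\operatorname{area}\{\zeta\in\mathbb D_r:w>\delta\}\le\delta. \tag{21}$$

*Step 2: the small set contributes little.* Let
$$I(r)=\int_{\mathbb D_r}w,\qquad n(r)=\min(\Xi_N(\mathbb D_r),\mu_N(\mathbb D_r)).$$
Testing (19) against a cutoff shows that both measures have mass at most $n(3r)+C_rI(3r)$ on $\mathbb D_{2r}$. On that disc, $w$ is the logarithmic potential of the restriction of $\Delta w$, plus a harmonic function. The logarithm is locally square integrable, so the mean value property gives
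$$\|w\|_{L^2(\mathbb D_r)}\le C_r\big(n(3r)+I(3r)\big).$$
By (21) and Cauchy–Schwarz,
$$I(r)\le C_r\sqrt\delta\,\big(1+n(3r)+I(3r)\big).$$
On any fixed disc, $I\le N^2$ w.o.p., since $\|X\|\le N$ w.o.p. and the logarithm is locally integrable. Iterate the last inequality $k$ times, with $k$ fixed so that $\delta^{k/2}N^2\le\sqrt\delta$. This gives $I(r)\le C\sqrt\delta\,(1+n(3^kr))$ with probability tending to one. Since $n(3^kr)$ is tight, the lemma follows. ∎

## 7. Proof of Theorem 1

Let $f\in C_c^\infty(\mathbb C)$ be real, and put $f_s=f(\cdot+s/(N\ell))$. Since $\mu_N(f)=\frac1{4\pi}\int\Delta f\,L$ and $\int\Delta f=0$, the function $\Phi=g(\mu_N(f))$ is an observable. Its shift is $\Phi_s=g(\mu_N(f_s))$.

The sequence $1/(N\ell)$ is bounded. Either it tends to zero, or $\Xi$ is invariant in law under real translations. In both cases $\Xi_N^G(f_s)\Rightarrow\Xi(f)$ for each fixed $s$. As $\Xi_N^G$ is tight, Lemma 11 and (19) give $\mu_N^G(f_s)\Rightarrow\Xi(f)$.

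The functions $\tilde\psi_N$ have integral one and are bounded by $C/(1+s^2)$. Proposition 9 and dominated convergence therefore give
$$\int\psi(s)\,\mathbb E\,g(\mu_N(f_s))\,ds\longrightarrow\mathbb E\,g(\Xi(f)).$$
Thus, if $S$ is independent of $X$ with density $\psi$,
$$\mu_N(f_S)\Rightarrow\Xi(f). \tag{22}$$
Take $f\ge0$ equal to 1 on a large disc, and restrict to the event $|S|\le1$, which has positive probability. This shows that $\mu_N$ is tight.

For any $\kappa>0$, the density of $\kappa S$ also has compactly supported Fourier transform. So (22) holds with $\kappa S$ in place of $S$. When $|\kappa S|\le1$,
$$|\mu_N(f_{\kappa S})-\mu_N(f)|\le C\kappa|S|\,\mu_N(\mathbb D_r),$$
where $C$ and $r$ depend only on $f$ and $c$. Letting $N\to\infty$ and then $\kappa\to0$ gives $\mu_N(f)\Rightarrow\Xi(f)$.

Finally, since $\mu_N$ is tight, Lemma 11 and (19) give $\Xi_N(f)-\mu_N(f)\to0$ in probability. Hence $\Xi_N(f)\Rightarrow\Xi(f)$ for every real $f\in C_c^\infty(\mathbb C)$. This is equivalent to $\Xi_N\Rightarrow\Xi$. ∎
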